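\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\def\PP{\mathbf{P}}
\def\CC{\mathbf{C}}
\def\ZZ{\mathbf{Z}}
\def\D{\mathbf{D}}
\def\OO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\Pic{{\rm Pic}}
\def\Bl{{\rm Bl}}
\def\SL{{\rm SL}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{variant}[theorem]{Variant}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Derived equivalence without $K$-equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\setlength{\parskip}{.09 in}
\maketitle

\section{The conjecture and its counterexamples}

This note shows that birational varieties of non-negative Kodaira dimension can be derived equivalent without being $K$-equivalent, and determines exactly in which dimensions and Kodaira dimensions this happens. The question comes from Kawamata's conjecture (\cite{Ka} Conjecture 1.2) that the two relations agree within a birational class. Uehara \cite{Ue1} showed by means of rational elliptic surfaces that derived equivalence does not imply $K$-equivalence in this generality. His examples have Kodaira dimension $-\infty$, and leave open the following part of the conjecture (cf.\ the discussion in \cite{Ito} \S5).

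\begin{conjecture}\label{conj}
Let $X$ and $Y$ be birational smooth projective varieties of non-negative Kodaira dimension. If $\D(X)\simeq \D(Y)$, then $X$ and $Y$ are $K$-equivalent.
\end{conjecture}

All varieties are complex, and $\D(X)$ stands for $\D^{\rm b}({\rm Coh}(X))$. A birational map $X\dashrightarrow Y$ is a \emph{$K$-equivalence} if $K_X$ and $K_Y$ have linearly equivalent pull-backs to a smooth projective variety $W$ resolving the map. An effective exceptional divisor does not move in its linear system, so this amounts to the equality $K_{W/X}=K_{W/Y}$. Thus a $K$-equivalence preserves all discrepancies, and in particular contracts no divisor. The varieties are \emph{$K$-equivalent} if at least one birational map between them is a $K$-equivalence.

Kawamata proved Conjecture \ref{conj} in each of the following situations:

\noindent
$\bullet$~ $X$ is of general type (\cite{Ka} Theorem 1.4(2)).

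\noindent
$\bullet$~ $K_X$ is nef (\cite{Ka} Theorem 1.4(1) and Lemma 4.4).

\noindent
$\bullet$~ $X$ has an extremal contraction taking a prime divisor to a point (\cite{Ka} Proposition 3.3).

The simplest varieties not covered by these results are the blow-ups of minimal models along a curve. The main result is that the conjecture already fails for them.

\begin{theorem}\label{main}
Let $n\ge 3$ and $0\le \kappa\le n-1$. There exist a simply connected smooth projective $n$-fold $M$, with $K_M$ nef and $\kappa(M)=\kappa$, and two smooth fibers $F$, $F'$ of an elliptic fibration on $M$, such that the blow-ups $X=\Bl_F M$ and $Y=\Bl_{F'}M$ have the following properties:

\noindent
(i) $\D(X)\simeq\D(Y)$.

\noindent
(ii) Every birational map $X\dashrightarrow Y$ or $Y\dashrightarrow X$ contracts a divisor. In particular, $X$ and $Y$ are not $K$-equivalent.
\end{theorem}

For $n=3$ and $\kappa=0$, these are two blow-ups of a single simply connected Calabi--Yau threefold. In all cases $F$ and $F'$ are isomorphic members of a connected smooth family. Hence $X$ and $Y$ are also deformation equivalent, and have the same class in the Grothendieck ring of varieties.

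A curve or surface of non-negative Kodaira dimension either has nef canonical class or contains a $(-1)$-curve. Kawamata's results and Theorem \ref{main} therefore account for all dimensions and Kodaira dimensions.

\begin{corollary}
Let $0\le\kappa\le n$. Conjecture \ref{conj} holds for all varieties of dimension $n$ and Kodaira dimension $\kappa$ if and only if $n\le 2$ or $\kappa=n$.
\end{corollary}

In view of (ii), one might try to repair the conjecture by assuming from the start that $X$ and $Y$ are isomorphic in codimension one. This does not suffice.

\begin{variant}\label{small}
For $n\ge 5$ and $0\le\kappa\le n-1$, there exist simply connected smooth projective $n$-folds of Kodaira dimension $\kappa$ which are derived equivalent and isomorphic in codimension one, but not $K$-equivalent.
\end{variant}

Nor is the number of $K$-equivalence classes of birational derived partners bounded in terms of the dimension.

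\begin{variant}\label{many}
For $n\ge 3$ and $m\ge 2$, there exist an abelian $n$-fold $A$ and elliptic curves $F_1,\dots,F_m\subset A$ such that the varieties $\Bl_{F_i}A$ are all derived equivalent, while no two of them are $K$-equivalent.
\end{variant}

The equivalences come from the action of autoequivalences on ${\rm Aut}^0\times\Pic^0$, due to Orlov \cite{Or} for abelian varieties and to Rouquier \cite{Ro} in general. On an elliptic curve this action mixes the two factors. It can conjugate the translation by a torsion point to the translation by twice that point, even when no automorphism of the curve does so. This gives two fibrations $M_1, M_2\to B$ which remain derived equivalent after blowing up points of $B$. I will arrange for $M_1$ and $M_2$ to be isomorphic, but not birational over $B$. Blowing up the fibers over a very general point then forces any $K$-equivalence to be a map over $B$.

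Several ingredients are familiar. The two fibrations are related as in Bridgeland's work \cite{Br} on elliptic surfaces, which also underlies Uehara's examples in \cite{Ue1} and his non-birational minimal threefolds in \cite{Ue2}. Non-minimal derived partners, in general not birational, appear in \cite{Ka} Remark 3.4. The quotients in \S2 are a dihedral version of the Borcea--Voisin construction \cite{Bo}, \cite{Vo}, and Variant \ref{many} rests on the failure of cancellation for abelian varieties, discovered by Shioda \cite{Sh2}. Theorem \ref{main} is proved in \S2, and the two variants in \S3.

\section{A proof of Theorem \ref{main}}

Fix an odd integer $N\ge5$, an elliptic curve $E$ without complex multiplication, and a point $P\in E$ of order $N$. Let
$$G=\langle r,s ~|~ r^N=s^2=1,\ srs=r^{-1}\rangle$$
be the dihedral group of order $2N$. Its \emph{reflections} $r^is$ are all conjugate, and generate $G$. For an integer $k$ prime to $N$, denote by $E_k$ the curve $E$ with the action
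$$r(x)=x+kP,\qquad s(x)=-x.$$
Groups act diagonally on products, and $\D^G$ is the bounded derived category of $G$-equivariant coherent sheaves.

\noindent
{\bf An equivariant kernel.}
For $c=(a,\alpha)\in E\times\Pic^0(E)$, let $T_c$ be the autoequivalence $t_{a*}(-)\otimes\alpha$ of $\D(E)$. I will use the following results of Orlov (\cite{Or} \S2, Proposition 3.2 and Theorem 4.14). Every autoequivalence $\Phi$ of $\D(E)$ has a shifted sheaf as its kernel, and determines an automorphism $f_\Phi$ of $E\times \Pic^0(E)\simeq E\times E$ by the rule
$$\Phi\circ T_c\circ \Phi^{-1}\simeq T_{f_\Phi(c)}.$$
The assignment $\Phi\mapsto f_\Phi$ is a homomorphism onto $\SL_2(\ZZ)$, whose kernel consists of the shifts of the functors $T_c$.

\begin{proposition}\label{kernel}
Let $Z$ be a smooth projective variety with an action of a subgroup $G'\subseteq G$. For every $k$ prime to $N$ one has
$$\D^{G'}(E_1\times Z)\simeq\D^{G'}(E_k\times Z).$$
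\end{proposition}

\begin{proof}
Choose integers $u,v$ with $kv-Nu=1$, and an autoequivalence $\Phi$ whose kernel is a sheaf and for which
$$f_\Phi=\begin{pmatrix}k&u\\ N&v\end{pmatrix}.$$
Then $f_\Phi(P,0)=(kP,0)$, which says that
\begin{equation}\label{rotation}
\Phi\circ t_{P*}\simeq t_{kP*}\circ\Phi.
\end{equation}
Put $\iota=(-1)_*$. Since $f_\iota=-1$ is central, we have $\iota\Phi\iota\simeq T_c\Phi$ for some $c$; no shift occurs, as the kernels on both sides are sheaves. Write $c=2c'$. Then
$$\iota (T_{c'}\Phi)\iota\simeq T_{-c'}T_c\Phi\simeq T_{c'}\Phi.$$
Replacing $\Phi$ by $T_{c'}\Phi$ does not change $f_\Phi$, so we may assume that $\Phi$ commutes with $\iota$ and satisfies (\ref{rotation}).

By the uniqueness of kernels, the isomorphism class of the kernel $\cP$ of $\Phi$ is now invariant under the action of $G$ on $E_1\times E_k$. Being the kernel of an equivalence, $\cP$ is simple. The obstruction to linearizing it therefore lies in $H^2(G,\CC^*)$. This group vanishes, since $N$ is odd and so all Sylow subgroups of $G$ are cyclic.

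It follows that $\cP\boxtimes\OO_{\Delta_Z}$ is the kernel of an equivalence $\D(E_1\times Z)\simeq\D(E_k\times Z)$, and is linearized for the diagonal action of $G'$. A kernel with these two properties induces an equivalence of the equivariant categories, by \cite{Pl} Lemma 5.
\end{proof}

\noindent
{\bf The elliptic fibrations.}
Let $Z$ be a smooth projective variety of dimension $n-1\ge2$, with a faithful action of $G$ such that:

\noindent
{\bf (a)} The fixed locus of $s$ is non-empty and of pure codimension one.

Nontrivial powers of $r$ have no fixed points on $E_k\times Z$, so the fixed loci of the $N$ reflections are pairwise disjoint. Their union $\Sigma$ is smooth, of pure codimension two. Set
$$M_k=M_k(Z):=\Bl_\Sigma(E_k\times Z)/G.$$
The quotient $(E_k\times Z)/G$ has transversal $A_1$ singularities, and $M_k$ is its smooth projective crepant resolution. The quotient map from $E_k\times Z$ is \'etale in codimension one. Thus $K_{M_k}$ and $K_{E\times Z}$ are pull-backs of the same divisor on $(E_k\times Z)/G$, which gives
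\begin{equation}\label{kodaira}
\kappa(M_k)=\kappa(Z),\qquad K_{M_k}\ \text{nef}\iff K_Z\ \text{nef}.
\end{equation}

Put $B=Z/G$, and let $B^\circ\subset B$ be the smooth open set parametrizing free orbits. The projection to $Z$ induces a morphism
$$\pi_k: M_k\longrightarrow B$$
which is smooth over $B^\circ$, with fibers $F_{k,b}\simeq E$. By a \emph{modification} $B'\to B$ I will mean a sequence of blow-ups along smooth centers lying over finitely many points of $B^\circ$.

\begin{proposition}\label{partners}
For every modification $B'\to B$, the smooth projective varieties $M_1\times_BB'$ and $M_k\times_BB'$ are derived equivalent.
\end{proposition}

\begin{proof}
Since $Z\to B$ is \'etale over $B^\circ$, the $G$-variety $Z'=Z\times_BB'$ is smooth. It satisfies (a), and $M_k(Z')=M_k(Z)\times_BB'$. We may therefore assume that $B'=B$.

The variety $W_k=(E_k\times Z)/\langle r\rangle$ is smooth, and $s$ induces an involution $\sigma$ on it whose fixed locus has pure codimension two. In particular $\omega_{W_k}$ is locally trivial as an equivariant sheaf. The main component of the $\langle\sigma\rangle$-Hilbert scheme of $W_k$ is $M_k$, as one sees on the local model $(\CC^2/\pm1)\times\CC^{n-2}$. The fiber product of $M_k$ with itself over $W_k/\sigma$ has dimension $n$. The McKay equivalence of \cite{BKR} Theorem 1.1 holds as soon as this dimension is at most $n+1$, and so
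$$\D(M_k)\simeq \D^{\langle\sigma\rangle}(W_k)\simeq\D^G(E_k\times Z).$$
Now apply Proposition \ref{kernel}.
\end{proof}

\noindent
{\bf Birational maps.}
Only $M_1$ and $M_2$ are needed for the theorem. I impose four more conditions on $Z$; examples satisfying all of them are given at the end of the section.

\noindent
{\bf (b)} There is an automorphism $\varphi$ of $Z$ with $\varphi s=s\varphi$ and $\varphi r^2=r\varphi$.

\noindent
{\bf (c)} $\omega_Z$ is globally generated.

\noindent
{\bf (d)} Every morphism $Z\to E$ is constant.

\noindent
{\bf (e)} The group $\Gamma$ of all lifts of elements of $G$ to the universal cover $\widetilde Z$ is generated by those lifts of reflections which have a fixed point.

\noindent
When $Z$ is simply connected, (d) is automatic and (e) follows from (a).

By (b), $\varphi$ normalizes $G$, and so induces an automorphism $\bar\varphi$ of $B$ preserving $B^\circ$. The map ${\rm id}\times\varphi$ carries the actions of $r^2$ and $s$ on $E_1\times Z$ to those of $r$ and $s$ on $E_2\times Z$. As $r^2$ and $s$ generate $G$, it descends to an isomorphism
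\begin{equation}\label{theta}
\theta:M_1\overset{\sim}{\longrightarrow}M_2,\qquad \pi_2\circ\theta=\bar\varphi\circ\pi_1.
\end{equation}

\begin{lemma}\label{overB}
There is no birational map $\psi:M_1\dashrightarrow M_2$ with $\pi_2\circ\psi=\pi_1$.
\end{lemma}

\begin{proof}
Such a map is an isomorphism between the generic fibers. After the Galois extension $\CC(B)\subset\CC(Z)$, both of these become $E_{\CC(Z)}$. We obtain a $G$-equivariant birational map
$$E_1\times Z\dashrightarrow E_2\times Z,\qquad (x,z)\mapsto(\pm x+a(z),z).$$
The rational map $a:Z\dashrightarrow E$ is a morphism since $Z$ is smooth, and is constant by (d). Equivariance with respect to $r$ then reads $\pm P=2P$, which is impossible for $N\ge5$.
\end{proof}

\begin{lemma}\label{pi1}
The varieties $M_k$ are simply connected.
\end{lemma}

\begin{proof}
Let $\Gamma_k$ be the group of all lifts of elements of $G$ to the universal cover $\CC\times\widetilde Z$ of $E_k\times Z$. It is an extension of $\Gamma$ by $\pi_1(E)$, hence is generated by the set of all preimages of the generators in (e). Any such preimage acts on $\CC$ by a map $t\mapsto -t+c$, and so has a fixed point on $\CC\times\widetilde Z$.

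Let $U$ be the blow-up of $\CC\times\widetilde Z$ along the preimage of $\Sigma$. It is a simply connected manifold, on which $\Gamma_k$ acts properly discontinuously with quotient $M_k$. At the fixed points just found, our generators act as $-1$ on the normal space to the center of the blow-up. They therefore have fixed points on $U$ as well. By Armstrong's theorem \cite{Ar}, $\pi_1(U/\Gamma_k)$ is the quotient of $\Gamma_k$ by the subgroup generated by the elements having fixed points, so it is trivial.
\end{proof}

\begin{lemma}\label{countable}
Every birational map $M_1\dashrightarrow M_2$ is an isomorphism in codimension one, and there are only countably many such maps.
\end{lemma}

\begin{proof}
By (c) and (\ref{kodaira}), both varieties have nef canonical class and non-negative Kodaira dimension. The first assertion holds for any two smooth projective varieties with nef canonical class (\cite{Ka} Lemmas 4.2 and 4.4). Consequently a birational map $\psi$ identifies the line bundles on $M_1$ and $M_2$, together with their sections.

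Fix a very ample line bundle $L$ on $M_2$. By Lemma \ref{pi1} the group $\Pic(M_1)$ is countable, so there are countably many possibilities for $\psi^*L$. Two maps with the same $\psi^*L$ differ by an automorphism of $M_2$ induced by a projective transformation of $\PP H^0(M_2,L)$. These automorphisms form a linear algebraic group. This group is finite, since otherwise the orbits of a one-parameter subgroup would make $M_2$ uniruled.
\end{proof}

\begin{lemma}\label{point}
A very general point $b\in B^\circ$ has the following property. Let $\psi:M_k\dashrightarrow M_l$ be any birational map, where $\{k,l\}=\{1,2\}$. Then $\psi$ is a local isomorphism at the generic point $\eta$ of $F_{k,b}$, and for every integer $j$
$$\pi_l(\psi(\eta))=\bar\varphi^{j}(b)\quad\Longrightarrow\quad \pi_l\circ\psi=\bar\varphi^{j}\circ\pi_k.$$
\end{lemma}

\begin{proof}
For each pair $(\psi,j)$, choose a dense open set $V_{\psi,j}\subset M_k$ on which $\psi$ is an open immersion. If $\pi_l\circ\psi\neq\bar\varphi^{j}\circ\pi_k$, shrink it so that these two maps differ at each of its closed points. The image $\pi_k(V_{\psi,j})$ contains a dense open subset of $B^\circ$. By Lemma \ref{countable} there are countably many pairs, so a very general $b$ lies in all of these subsets. The irreducible curve $F_{k,b}$ then meets every $V_{\psi,j}$, which gives both assertions.
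\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that we are given $Z$ of dimension $n-1$ and Kodaira dimension $\kappa$, satisfying (a)--(e). By (\ref{kodaira}) and Lemma \ref{pi1}, the $n$-fold $M=M_1$ is simply connected, with nef canonical class and Kodaira dimension $\kappa$. Choose $b$ as in Lemma \ref{point}, let $B'=\Bl_bB$, and put
$$X=M_1\times_BB'=\Bl_{F_{1,b}}M_1,\qquad Y=M_2\times_BB'=\Bl_{F_{2,b}}M_2.$$
By (\ref{theta}), $Y$ is the blow-up of $M$ along the fiber over $\bar\varphi^{-1}(b)$. Proposition \ref{partners} gives (i).

For (ii), suppose that a birational map $X\dashrightarrow Y$ does not contract the exceptional divisor $D$ of $X\to M_1$. Let $\psi:M_1\dashrightarrow M_2$ be the induced map. Since $\psi$ is an isomorphism in codimension one, $D$ is exceptional over $M_2$ as well. Its image in $Y$ must then be the exceptional divisor of $Y\to M_2$. Thus the valuation defined by $D$ has center $F_{1,b}$ on $M_1$ and center $F_{2,b}$ on $M_2$. Lemma \ref{point}, with $j=0$, gives $\pi_2\circ\psi=\pi_1$, contradicting Lemma \ref{overB}. The same argument applies to maps $Y\dashrightarrow X$.

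It remains to construct $Z$. There are three cases, which together cover all pairs $(n,\kappa)$ in the statement.

\emph{Case 1: $n=3$ and $\kappa=0,1$.} For $N=7$ or $9$, let $S_N\to X_1(N)$ be the elliptic modular surface \cite{Sh1}. This is the relatively minimal smooth compactification of the space of triples $(J,p,x)$, where $J$ is an elliptic curve, $p\in J$ has order $N$, and $x\in J$. For these values of $N$ the base is $\PP^1$ and all singular fibers are of multiplicative type. The Euler number of $S_N$ is thus the degree of the $j$-map, namely $24$ for $N=7$ and $36$ for $N=9$. By the canonical bundle formula, $\omega_{S_7}$ is trivial and $\omega_{S_9}$ is the pull-back of $\OO_{\PP^1}(1)$. So (c) holds, and the Kodaira dimensions are $0$ and $1$. Both surfaces are simply connected, being elliptic over $\PP^1$ with a section and a singular fiber. This gives (d), and (e) will follow from (a).

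The formulas
$$r(J,p,x)=(J,p,x+p),\quad s(J,p,x)=(J,p,-x),\quad \varphi(J,p,x)=(J,2p,x)$$
define birational maps of $S_N$, which are automorphisms since $K_{S_N}$ is nef. They give a faithful action of $G$ satisfying (b). The involution $s$ fixes the zero section, and acts as $-1$ on holomorphic $2$-forms. As these forms generate $\omega_{S_N}$, the differential of $s$ has determinant $-1$ at every fixed point. Hence the fixed locus has pure dimension one, and $Z=S_N$ satisfies (a).

\emph{Case 2: $n\ge4$ and $0\le\kappa\le n-2$.} Take $N=7$. Let $\zeta$ be a primitive cube root of unity, and $C=\CC/\ZZ[\zeta]$. The eigenvalues of $\zeta$ on the $7$-torsion of $C$ are $2$ and $4$, so there is a point $q\in C$ of order $7$ with $\zeta q=4q$. Define
$$r(y)=y+q,\qquad s(y)=-y,\qquad\varphi(y)=\zeta y.$$
Then $\varphi$ commutes with $s$, and $\varphi r^2(y)=\zeta y+8q=r\varphi(y)$.

Let $T\subset(\PP^1)^{n-1}$ be a smooth divisor of multidegree $(3,\dots,3,2,\dots,2)$, with exactly $\kappa$ entries equal to $3$. Since $\dim T\ge2$, it is simply connected by the Lefschetz theorem. By adjunction, $\omega_T$ is the pull-back of $\OO(1,\dots,1)$ under the surjective projection $T\to(\PP^1)^\kappa$. It is therefore globally generated, and $\kappa(T)=\kappa$.

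Take $Z=C\times T$, with $G$ and $\varphi$ acting trivially on $T$. Conditions (a), (b) and (c) are clear. Condition (d) holds because ${\rm Alb}(Z)=C$ has complex multiplication, so is not isogenous to $E$. Finally, $\Gamma$ acts on $\widetilde Z=\CC\times T$ as the group of maps $t\mapsto\pm t+c$, with $c$ ranging over a lattice. It is generated by the maps $t\mapsto -t+c$, which is (e).

\emph{Case 3: $n\ge3$ and $\kappa=n-1$.} Take $N=7$ and $S=S_7$. Here $\varphi^3={\rm id}$, so $r,s,\varphi$ generate a finite group. Applying Noether normalization to the quotient by this group, we get an invariant finite morphism $h:S\to\PP^2$. Let
$$Z\subset S\times\PP^{n-2}$$
be the pull-back under $h\times{\rm id}$ of a general divisor of bidegree $(1,n)$. It is an ample divisor, smooth by Bertini's theorem and simply connected by the Lefschetz theorem. Its canonical bundle is the restriction of $h^*\OO(1)\boxtimes\OO(1)$, which is ample and globally generated.

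The automorphisms $r,s,\varphi$, acting on the first factor, preserve $Z$. The action of $G$ is faithful since $Z$ surjects onto $S$. The fixed locus of $s$ is $Z\cap(S^s\times\PP^{n-2})$. It is non-empty because $Z$ is ample, and has pure codimension one in $Z$ because $Z$ is general. Hence (a)--(e) hold.
\end{proof}

\section{Further counterexamples}

\noindent
{\bf Small birational maps.}
For Variant \ref{small} the blow-up of $B$ is replaced by two local modifications with the same exceptional divisors. Let $d=\dim B=n-1\ge4$. Blow up a point $b\in B^\circ$, and in the exceptional divisor $\Pi\simeq\PP^{d-1}$ choose a line $\ell$ and a hyperplane $H$ meeting in a single point $o$. Consider the following two ways to continue:

\noindent
$\bullet$~ \emph{Type I:} blow up $\ell$, and then the strict transform of $H$.

\noindent
$\bullet$~ \emph{Type II:} blow up $H$, and then the strict transform of $\ell$.

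\noindent
All centers are smooth, and both modifications extract the same three divisors over $b$. Let $w$ be the divisorial valuation given by the order of vanishing at $o\in\Bl_bB$.

\begin{lemma}\label{discrepancy}
The discrepancy of $w$ is $1$ on the modification of type I, and $d-2$ on that of type II.
\end{lemma}

\begin{proof}
Choose coordinates at $o$ in which
$$\Pi=\{x_d=0\},\qquad \ell=\{x_2=\dots=x_d=0\},\qquad H=\{x_1=x_d=0\}.$$
The two blow-ups are then toric. They are the star subdivisions of the cone $\langle e_1,\dots,e_d\rangle$ at $v_\ell=e_2+\dots+e_d$ and $v_H=e_1+e_d$, and
$$w=e_1+\dots+e_d=e_1+v_\ell=v_H+e_2+\dots+e_{d-1}.$$
The fan of type I contains the cone $\langle e_1,v_\ell\rangle$, and the fan of type II contains $\langle v_H,e_2,\dots,e_{d-1}\rangle$. So $w$ is obtained by blowing up a smooth center of codimension $2$ in the first case, and of codimension $d-1$ in the second.
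\end{proof}

\begin{proof}[Proof of Variant \ref{small}]
Take $Z$ from Case 2 or Case 3 above. Then $\bar\varphi^3={\rm id}$, while $\bar\varphi\ne{\rm id}$ by (\ref{theta}) and Lemma \ref{overB}. Choose $b$ as in Lemma \ref{point}, such that the points $b_j=\bar\varphi^j(b)$, $j=0,1,2$, are distinct. Choose $\ell$ and $H$ over $b_0$, and transport them to $b_1$ and $b_2$ by means of $\bar\varphi$. Let $B'\to B$ be of type I over $b_0$, and of type II over $b_1$ and $b_2$. The varieties
$$X=M_1\times_BB',\qquad Y=M_2\times_BB'$$
are simply connected of Kodaira dimension $\kappa$, and are derived equivalent by Proposition \ref{partners}. Their exceptional divisors over $M_1$ and $M_2$ are the preimages of the nine exceptional divisors of $B'\to B$. The corresponding nine valuations are permuted by $\bar\varphi$. Hence $\theta$ induces a map $X\dashrightarrow Y$ which is an isomorphism in codimension one.

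Suppose that there is a $K$-equivalence $X\dashrightarrow Y$, inducing $\psi:M_1\dashrightarrow M_2$. As in the proof of Theorem \ref{main}, an exceptional divisor of $X$ with center $F_{1,b_0}$ is sent to an exceptional divisor of $Y\to M_2$. The center of the latter is some $F_{2,b_j}$. Lemma \ref{point} gives $\pi_2\circ\psi=\bar\varphi^j\circ\pi_1$, and Lemma \ref{overB} gives $j\neq0$.

Let $w_i$ be the valuation $w$ over $b_i$. Over $B^\circ$ the morphisms $\pi_k$ are smooth with irreducible fibers. So the preimage of a prime divisor representing $w_i$ is a prime divisor over $M_k\times_BB'$, with the same discrepancy as $w_i$ has on $B'$. Now $\psi$ covers $\bar\varphi^j$ and is a local isomorphism at the generic point of $F_{1,b_0}$. It therefore identifies the preimage of $w_0$ over $X$ with the preimage of $w_j$ over $Y$. By Lemma \ref{discrepancy} their discrepancies are $1$ and $d-2\ge2$, a contradiction.
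\end{proof}

\noindent
{\bf Blow-ups of abelian varieties.}
If one does not ask for simply connected examples, the reflections can be dispensed with. The birational maps can then be written down directly, and no very general point is needed.

\begin{proof}[Proof of Variant \ref{many}]
Take for $N$ a prime larger than $2m$. Let $E'$ be an elliptic curve without complex multiplication and not isogenous to $E$, and let $Q\in E'$ have order $N$. For $1\le k\le m$, consider the abelian $n$-fold
$$A_k=(E^{n-1}\times E')/\langle(kP,0,\dots,0,Q)\rangle.$$
Both $E^{n-1}$ and $E'$ embed in $A_k$. Let $F_k\subset A_k$ be the image of the first factor $E$, and $X_k=\Bl_{F_k}A_k$.

Since $n-1\ge2$, there is a matrix in $\SL_{n-1}(\ZZ)$ with first column $(k,N,0,\dots,0)$. It sends $(P,0,\dots,0)$ to $(kP,0,\dots,0)$, and so induces an isomorphism $A_1\simeq A_k$. Thus each $X_k$ is the blow-up of $A=A_1$ along an elliptic curve.

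Let $Z$ be the blow-up of $E^{n-2}\times E'$ along the finite subgroup generated by $(0,Q)$, with $r$ acting as the translation by this point. Then $X_k=(E_k\times Z)/\langle r\rangle$. The action is free, so Proposition \ref{kernel} with $G'=\langle r\rangle$ gives $\D(X_k)\simeq\D(X_1)$.

Suppose finally that $X_k\dashrightarrow X_l$ is a $K$-equivalence. The induced birational map $\psi:A_k\dashrightarrow A_l$ is an isomorphism of varieties. The exceptional divisor is not contracted, so $\psi(F_k)=F_l$. After translating by a point of $F_l$, we may assume that $\psi$ is a homomorphism. As $E$ and $E'$ are not isogenous, $\psi$ restricts to automorphisms of $E^{n-1}$ and of $E'$. It acts by $\pm1$ on $E'$, and also by $\pm1$ on the first factor of $E^{n-1}$, which it preserves. For suitable signs we must then have
$$(\pm kP,0,\dots,0,\pm Q)\in\langle(lP,0,\dots,0,Q)\rangle.$$
This means that $k\equiv\pm l \pmod N$, and $N>2m$ forces $k=l$.
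\end{proof}

\begin{thebibliography}{BKR}

\bibitem[Ar]{Ar} M. A. Armstrong, \emph{The fundamental group of the orbit space of a discontinuous group}, Proc. Cambridge Philos. Soc. \textbf{64} (1968), 299--301.

\bibitem[Bo]{Bo} C. Borcea, \emph{$K3$ surfaces with involution and mirror pairs of Calabi--Yau manifolds}, in Mirror symmetry II, Amer. Math. Soc., 1997, 717--743.

\bibitem[Br]{Br} T. Bridgeland, \emph{Fourier--Mukai transforms for elliptic surfaces}, J. Reine Angew. Math. \textbf{498} (1998), 115--133.

\bibitem[BKR]{BKR} T. Bridgeland, A. King and M. Reid, \emph{The McKay correspondence as an equivalence of derived categories}, J. Amer. Math. Soc. \textbf{14} (2001), 535--554.

\bibitem[It]{Ito} D. Ito, \emph{Gluing of Fourier--Mukai partners in a triangular spectrum and birational geometry}, arXiv:2309.08147.

\bibitem[Ka]{Ka} Y. Kawamata, \emph{$D$-equivalence and $K$-equivalence}, J. Differential Geom. \textbf{61} (2002), 147--171.

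\bibitem[Or]{Or} D. Orlov, \emph{Derived categories of coherent sheaves on abelian varieties and equivalences between them}, Izv. Math. \textbf{66} (2002), 569--594.

\bibitem[Pl]{Pl} D. Ploog, \emph{Equivariant autoequivalences for finite group actions}, Adv. Math. \textbf{216} (2007), 62--74.

\bibitem[Ro]{Ro} R. Rouquier, \emph{Automorphismes, graduations et cat\'egories triangul\'ees}, J. Inst. Math. Jussieu \textbf{10} (2011), 713--751.

\bibitem[Sh1]{Sh1} T. Shioda, \emph{On elliptic modular surfaces}, J. Math. Soc. Japan \textbf{24} (1972), 20--59.

\bibitem[Sh2]{Sh2} T. Shioda, \emph{Some remarks on abelian varieties}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{24} (1977), 11--21.

\bibitem[Ue1]{Ue1} H. Uehara, \emph{An example of Fourier--Mukai partners of minimal elliptic surfaces}, Math. Res. Lett. \textbf{11} (2004), 371--375.

\bibitem[Ue2]{Ue2} H. Uehara, \emph{A counterexample of the birational Torelli problem via Fourier--Mukai transforms}, J. Algebraic Geom. \textbf{21} (2012), 77--96.

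\bibitem[Vo]{Vo} C. Voisin, \emph{Miroirs et involutions sur les surfaces $K3$}, Ast\'erisque \textbf{218} (1993), 273--323.

\end{thebibliography}

\end{document}
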